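\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\proof{\par\medskip\noindent{\bf Proof: }}
\def\proofof#1{\par\medskip\noindent{\bf Proof of #1: }}
\def\qed{\hfill$\square$\par\medskip}
\def\remark{\par\medskip\noindent{\bf Remark: }}

\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\F{\mathbf F}
\def\PP{\mathbf P}\def\Sph{\mathbb S}\def\LL{\mathbb L}
\def\Gm{\mathbf G_m}\def\hGm{\widehat{\mathbf G}_m}
\def\OO{\mathcal O}\def\Or{\mathfrak O}\def\Om{\mathcal O^{mot}}
\def\M{\mathcal M}\def\Mbar{\overline{\mathcal M}}
\def\cP{\mathcal P}\def\cH{\mathcal H}\def\cD{\mathcal D}
\def\cG{\mathcal G}\def\cE{\mathcal E}\def\cT{\mathcal T}\def\cK{\mathcal K}
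\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Pre}{Pre}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Real}{Re}
\def\CAlg{\mathrm{CAlg}}\def\CMon{\mathrm{CMon}}\def\Ab{\mathrm{Ab}}
\def\AbMon{\mathrm{AbMon}}\def\Lat{\mathrm{Lat}}\def\Spc{\mathrm{Spc}}
\def\BT{\mathrm{BT}}

\title{Orientations of derived formal groups\\ and motivic topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Hornbostel's adjunction for the derived motivic multiplicative group in the $\mathbf A^1$-local setting, which his erratum of 2017 left open. We then define motivic orientations of arbitrary derived formal groups of dimension one, and we determine exactly when they are classified by the corresponding Landweber exact motivic spectrum. As an application we construct, integrally and over any noetherian base of finite dimension, a sheaf of motivic $E_\infty$-ring spectra on the compactified moduli stack of elliptic curves. On the smooth locus it classifies oriented elliptic curves. Over $\C$, the Betti realization of its global sections is $Tmf$.
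(AMS subject classification: Primary 14F42, Secondary 14A30, 55N34, 55P43.)
\end{abstract}

\section{Introduction}

This article carries Lurie's theory of orientations over to motivic homotopy theory. We first prove the adjunction for the derived motivic multiplicative group stated in \cite[Theorem 1.2]{Ho}. We then replace the multiplicative group by an arbitrary derived formal group and study the motivic ring spectrum which classifies its orientations. For elliptic curves, this produces motivic versions of $TMF$ and $Tmf$ over $\Spec\Z$.

\medskip

In topology, a preorientation of a derived abelian group $G$ over an $E_\infty$-ring $A$ is a homomorphism $\mathbf{CP}^\infty\to G(A)$. It is an orientation if the associated Bott class is invertible. Lurie showed that $KU$ classifies orientations of the multiplicative group $\Gm=\Spec\Sph[\Z]$, and that $TMF$ is the ring of functions on the moduli stack of oriented elliptic curves \cite{Lu}, \cite{E2}. Hornbostel \cite{Ho} formulated a motivic version of the first result, with $BGL_1$ in place of $\mathbf{CP}^\infty$, and named a motivic version of the second as the long-term goal. His argument relies on an $\mathbf A^1$-local recognition principle which turned out to be false, and the erratum to \cite{Ho} leaves open whether his main theorem is true. It is, and our first result contains it.

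\begin{theorem}\label{main1}
Let $S$ be a noetherian scheme and $T=S^1$ or $T=\PP^1$. Let $A$ be an abelian monoid in motivic symmetric $T$-spectra over $S$. Let $N$ be an abelian monoid in simplicial presheaves on $Sm/S$, with objectwise homotopy group completion $N^{gp}$. Then there is a natural weak equivalence
$$Rmap_{AbMon(Sp^{\Sigma,T})}(\Sigma^\infty_TN^{gp}_+,A)\simeq Rmap_{AbMon(\Delta^{op}PrShv)}(N,\Gm(A)),$$
where both sides are derived with respect to the $\mathbf A^1$-local weak equivalences.
\end{theorem}

For a group $N$, applying $\pi_0$ gives \cite[Theorem 1.2]{Ho}.

\medskip

Our main results go beyond the multiplicative group. Let $S$ be noetherian of finite Krull dimension. Let $G$ be a one-dimensional formal group, in the sense of \cite{E2}, over a connective $E_\infty$-ring $R$. In section 3 we define orientations of $G$ over motivic $E_\infty$-$R$-algebras, and show that they are classified by a motivic $E_\infty$-ring $\Or_G$.

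We call $G$ {\it flat} if, for every formal group $H$ over a connective $E_\infty$-ring $B$, the derived scheme of isomorphisms between $H$ and $G$ is flat over $B$. This is the derived analogue of Landweber exactness. Zariski locally on $R$ the group $G$ has a coordinate, which makes $\pi_0R[\beta^{\pm1}]$ a graded algebra over the Lazard ring $\LL$. Here $\beta$ has bidegree $(2,1)$.

\begin{theorem}\label{main2}
For a formal group $G$ over $R$ with a coordinate, the following are equivalent.

(i) $G$ is flat.

(ii) $\pi_0R$ is Landweber exact, and for every $S$ and every $X\in SH(S)$ the natural map
$$\phi_X:MGL_{**}(X)\otimes_{\LL}\pi_0R[\beta^{\pm1}]\to(\Or_G)_{**}(X)$$
is an isomorphism.

(iii) The assertion of (ii) holds for $S=\Spec\Q$.
\end{theorem}

We prove flatness for the multiplicative group, for the universal elliptic curve, and for the Lubin--Tate formal groups of all heights. To state the elliptic case, let $\M\subset\Mbar$ be the moduli stack of elliptic curves and its Deligne--Mumford compactification. For a motivic $E_\infty$-ring $A$, write $A(S)$ for its $E_\infty$-ring of global sections. An {\it oriented elliptic curve over $A$} is a strict elliptic curve \cite{E1} over $\tau_{\geq0}A(S)$ together with an orientation of its formal group over $A$.

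\begin{theorem}\label{main3}
There is a sheaf $\Om$ of $E_\infty$-rings in $SH(S)$ on the small \'etale site of $\Mbar$ with the following properties.

(i) Let $U=\Spec R_0$ be \'etale over $\Mbar$, with a coordinate on its formal group. Then there is a natural multiplicative isomorphism
$$\Om(U)_{**}(X)\cong MGL_{**}(X)\otimes_{\LL}R_0[\beta^{\pm1}].$$

(ii) If $U$ is affine and \'etale over $\M$, then $\Map(\Om(U),A)$ is the space of oriented elliptic curves over $A$ together with a lift to $U$ of the resulting map $\Spec\pi_0A(S)\to\M$.

(iii) For affine $U$, the ring $\Om(U)$ is compatible with base change in $S$.

(iv) For $S=\Spec\C$, the Betti realizations of $TMF^{mot}:=\Om(\M)$ and $Tmf^{mot}:=\Om(\Mbar)$ are the $E_\infty$-rings $TMF$ and $Tmf$.
\end{theorem}

Let us compare this with earlier work. Naumann, Spitzweck and {\O}stv{\ae}r \cite{NSO} constructed the homology theories in (i), with multiplications up to phantom maps. This is not enough to form global sections. Motivic $E_\infty$-structures were known for algebraic $K$-theory \cite{GS}, \cite{NSO2}. Mazel-Gee \cite{MG} obtained them by obstruction theory for the Lubin--Tate theories of finite fields, as a first step towards a moduli-theoretic construction of motivic modular forms. Gheorghe, Isaksen, Krause and Ricka \cite{GIKR} constructed a connective spectrum $mmf$ over $\C$ after $2$-completion, using a topological model of the cellular category. See also Ricka's preprint \cite{Ri} over $\mathbf R$ and $\C$, Gregoric \cite{Gr} for the relation of that model to oriented formal groups, and \cite{Em}, \cite[section 6]{Mo} for recent accounts. We know of no earlier construction over a general base.

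Theorem \ref{main3} concerns the non-connective theories. We do not construct a connective spectrum with the mod $2$ cohomology of $mmf$, whose existence over general bases is conjectured in \cite{GIKR}. Nor do we claim that (iii) extends to global sections.

\medskip

Here are the ideas of the proofs. Theorem \ref{main1} is formal once one notices that no delooping is needed: $\Gm(A)$ is a limit of copies of a motivic space, so it is already local. (A proof by $\infty$-categories was anticipated by the referee of \cite{Ho}.) For Theorem \ref{main2}, we attach a derived formal group $H$ to periodic algebraic cobordism, imitating Lurie's Quillen formal group. After smashing with algebraic cobordism, $\Or_G$ becomes the ring of isomorphisms between $H$ and $G$. The problem is thereby moved into connective spectral algebraic geometry, where the main step is the flatness criterion of Theorem \ref{criterion}. That criterion uses the connected-\'etale decomposition of a $p$-divisible group, as does \cite[section 6]{E2}. Our treatment of the cusp follows the strategy of Davies and Linskens \cite{DL}, with the sphere spectrum in place of $KU$. Part (iv) adapts a vanishing line argument of Hopkins--Ravenel \cite{Ra} and Mathew--Meier \cite{MM}.

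\section{The multiplicative group: preorientations without deloopings}

This section proves Theorem \ref{main1}. We begin with notation for the whole article.

We use $\infty$-categories as in \cite{HTT}, \cite{HA}, write $\Spc$ for spaces, and write $\otimes$ for all smash products. Let $\Lat$ be the category of finitely generated free abelian groups. If $\cE$ has finite products, then $\Ab(\cE)$ denotes the $\infty$-category of product preserving functors $\Lat^{op}\to\cE$, written $\Lambda\mapsto N^\Lambda$. Thus $\Ab(\Spc)$ is the $\infty$-category of connective $H\Z$-modules. Using free abelian monoids instead of free abelian groups defines $\AbMon(\cE)$. We write $\CMon(\cE)$ for $E_\infty$-monoids.

Let $\cP$ be the $\infty$-category of presheaves of spaces on a small category, and let $\ell:\cP\to\cH\subset\cP$ be a localization which preserves finite products. Let $\cD$ be presentably symmetric monoidal. Let $F:\cP\to\cD$ be a symmetric monoidal functor which preserves colimits and inverts $\ell$-equivalences. Its right adjoint $U$ takes values in $\cH$. For $A\in\CAlg(\cD)$ define $\Gm(A)\in\Ab(\cP)$ by
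\begin{equation}\label{defGm}
\Gm(A)^\Lambda(X)=\Map_{\CMon(\Spc)}(\Lambda,UA(X))\simeq\Map_{\CAlg(\cD)}(F\Lambda,A^{FX}).
\end{equation}

\begin{proposition}\label{adj}
(i) $\AbMon(\cH)$ is the localization of $\AbMon(\cP)$ at the maps which are $\ell$-equivalences of underlying presheaves.

(ii) $\Gm(A)$ lies in $\Ab(\cH)$.

(iii) For $N\in\AbMon(\cP)$ there are natural equivalences
$$\Map_{\CAlg(\cD)}(F(N^{gp}),A)\simeq\Map_{\AbMon(\cP)}(N,\Gm(A))\simeq\Map_{\AbMon(\cH)}(\ell N,\Gm(A)).$$
\end{proposition}

\proof
(i) Both $\ell$ and the inclusion preserve finite products. Composition with them therefore gives an adjunction between $\AbMon(\cP)$ and $\AbMon(\cH)$ with fully faithful right adjoint. The left adjoint inverts exactly the maps described.

(ii) Consider the class of $K\in\CMon(\Spc)$ for which the presheaf $X\mapsto\Map_{\CMon(\Spc)}(K,UA(X))$ lies in $\cH$. It contains the free $E_\infty$-monoid on one generator, because $UA\in\cH$. It is closed under colimits, because $\cH$ is closed under limits. So it contains every $K$.

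(iii) The forgetful functor $\Ab(\Spc)\to\CMon(\Spc)$ preserves sifted colimits and finite products. On both sides finite products are coproducts, so it preserves all colimits and has a right adjoint. Since $Z^\Lambda=\Map(\Lambda,Z)$ for $Z\in\Ab(\Spc)$, this right adjoint sends $Y$ to $\Lambda\mapsto\Map_{\CMon(\Spc)}(\Lambda,Y)$. Apply this objectwise and compose with the adjunction between $\CMon(\cP)$ and $\CAlg(\cD)$ induced by $F$ and $U$. We find that $\Gm$ is right adjoint to $F:\Ab(\cP)\to\CAlg(\cD)$. Group completion is left adjoint to the inclusion $\Ab(\cP)\subset\AbMon(\cP)$, which gives the first equivalence. The second follows from (i) and (ii).
\qed

\proofof{Theorem \ref{main1}}
Let $\cP$ be presheaves on $Sm/S$ and let $\ell$ be the motivic localization, which preserves finite products \cite{MV}. Let $\cD$ be the $\infty$-category underlying motivic symmetric $T$-spectra, and $F=\Sigma^\infty_T(-)_+$.

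Presheaves of simplicial abelian monoids with the objectwise weak equivalences present $\AbMon(\cP)$, by \cite[5.5.9.3, 4.2.4.4]{HTT}. With the underlying motivic weak equivalences they present $\AbMon(\cH)$, by Proposition \ref{adj}(i). Abelian monoids in motivic symmetric spectra present $\CAlg(\cD)$, by \cite[Theorem 1.3]{PS}. Under these identifications the strong monoidal functor $\Sigma^\infty_T(-)_+$, which preserves all weak equivalences, induces $F$. The second expression in (\ref{defGm}) is the presheaf $Rmap(\Sigma^\infty_T\Z_+,A)$ of \cite{Ho}, with the group structure coming from $\Z$. Now apply Proposition \ref{adj}(iii).
\qed

The resulting bijection on $\pi_0$ is additive, since it is natural in $N$ and both additions are induced by the diagonal $N\to N\times N$.

\section{Flat formal groups and orientation classifiers}

This section introduces motivic orientations and proves the results about formal groups on which Theorems \ref{main2} and \ref{main3} rest.

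From now on $S$ is noetherian of finite Krull dimension and $T=\PP^1$. A {\it ring} is an $E_\infty$-ring spectrum, and ordinary commutative rings are called discrete. A {\it motivic ring} is an object of $\CAlg(SH(S))$. For a motivic ring $A$ and $X\in\cP$ we have the ring $A(X)=\map(\Sigma_T^\infty X_+,A)$. A {\it motivic $R$-algebra} is a motivic ring $A$ with a map $R\to A(S)$. A module $K$ over a ring $B$ is flat if $\pi_0K$ is flat over $\pi_0B$ and $\pi_*K=\pi_*B\otimes_{\pi_0B}\pi_0K$.

\subsection{Isomorphisms of formal groups}

We recall some definitions from \cite[section 1]{E2}. All our formal groups have dimension one. A formal group $G$ over a connective ring $R$ is an abelian group object in commutative $R$-coalgebras whose underlying coalgebra $C_G$ is flat, with $\pi_0C_G$ locally dual to a power series ring in one variable. Write $\OO_{G^\Lambda}$ for the dual of $C_{G^\Lambda}$. A {\it coordinate} is a generator $t$ of the augmentation ideal of $\pi_0\OO_G$; then $\pi_*\OO_G=\pi_*R[[t]]$.

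Equivalently, $G$ is a functor from connective $R$-algebras to $\Ab(\Spc)$. The space $G^\Lambda(B)$ is the union of those components of $\Map_R(\OO_{G^\Lambda},B)$ on which the augmentation ideal becomes nilpotent. Maps between such space-valued functors correspond to continuous maps of their rings of functions. Over a discrete ring one recovers the classical formal groups, whose moduli stack we denote by $\M_{fg}$.

Let $H$ be a formal group over a second connective ring $B$. For any $R\otimes B$-algebra $D$, let $\Hom(H,G)(D)$ be the space of homomorphisms $H\to G$ over $\tau_{\geq0}D$. Then
\begin{equation}\label{homformula}
\Hom(H,G)(D)\simeq\Map_{\Fun(\Lat,\CAlg_R)}\big(\OO_{G^\bullet},\map_B(C_{H^\bullet},D)\big).
\end{equation}
Indeed, naturality with respect to $\Lambda\to0$ forces a transformation to preserve augmentation ideals, so continuity is automatic. Moreover, $\OO_{G^\Lambda}$ is connective and $C_{H^\Lambda}$ is a projective $B$-module, so the right hand side depends only on $\tau_{\geq0}D$.

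\begin{lemma}\label{isom}
The functor $\Hom(H,G)$ is corepresented by a connective $R\otimes B$-algebra $Q(G,H)$. The subfunctor of isomorphisms is corepresented by a Zariski localization $I(G,H)$ of $Q(G,H)$. Both commute with base change in $R$ and in $B$, and
$$\Spec\pi_0I(G,H)=\Spec\pi_0R\times_{\M_{fg}}\Spec\pi_0B.$$
\end{lemma}

\proof
By (\ref{homformula}) the functor is accessible and preserves limits, so it is corepresented by some $Q$. As $\Map(Q,\tau_{\geq0}Q)\simeq\Map(Q,Q)$, the ring $Q$ is a retract of $\tau_{\geq0}Q$, hence connective. A homomorphism is invertible if and only if its derivative at the origin is. This derivative is a section of a line bundle on $\Spec\pi_0Q$, and we obtain $I(G,H)$ by inverting it. The remaining claims follow from the universal property.
\qed

\begin{definition}
The formal group $G$ is {\it flat} if $I(G,H)$ is a flat $B$-module for all $B$ and $H$.
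\end{definition}

Let $H_\LL$ be the formal group of the universal law over the discrete ring $\LL$. By Landweber's theorem, $\pi_0R$ is Landweber exact if and only if $\pi_0I(G,H_\LL)$ is flat over $\LL$. In particular, this holds when $G$ is flat.

\begin{lemma}\label{flatbasic}
(i) $G$ is flat if and only if $I(G,H_\LL)$ is flat over $\LL$.

(ii) Let $R\to R'$ be flat. If $G$ is flat, so is $G_{R'}$. The converse holds if $R\to R'$ is faithfully flat.
\end{lemma}

\proof
(i) A connective $B$-module $K$ is flat if and only if $K\otimes_B\pi_0B$ is flat over $\pi_0B$ \cite[7.2.2.15]{HA}. Flatness is Zariski local, and every classical formal group is locally pulled back from $H_\LL$.

(ii) The ring $I(G_{R'},H)=R'\otimes_RI(G,H)$ is flat, respectively faithfully flat, over $I(G,H)$.
\qed

\subsection{Motivic orientations}

Let $BGL_1\in\Ab(\cP)$ be the objectwise connected presheaf $X\mapsto K(\OO(X)^\times,1)$. It is motivically equivalent to $\PP^\infty$ \cite[section 4, Proposition 3.7]{MV}. For a motivic $R$-algebra $A$, let $G(A)\in\Ab(\cP)$ be the presheaf $X\mapsto G(\tau_{\geq0}A(X))$. As in \cite[Definition 5.1]{Ho}, the space of {\it preorientations} of $G$ over $A$ is
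$$\Pre(G;A)=\Map_{\Ab(\cP)}(BGL_1,G(A)).$$

A transformation $BGL_1^\Lambda\to\Map_R(\OO_{G^\Lambda},A(-))$ which is natural in $\Lambda$ preserves base points. Its source is objectwise connected, so it lands in $G^\Lambda(A)$. Since $A(-)$ takes colimits to limits, we obtain
\begin{equation}\label{preformula}
\Pre(G;A)\simeq\Map_{\Fun(\Lat,\CAlg_R)}\big(\OO_{G^\bullet},A(BGL_1^\bullet)\big).
\end{equation}

In particular, a preorientation maps the augmentation ideal $\mathfrak a\subset\pi_0\OO_G$ to $\tilde A^{0,0}(\PP^\infty)$, and from there to $\tilde A^{0,0}(\PP^1)=\pi_{2,1}A$. Products vanish in the reduced cohomology of the suspension $\PP^1$, so this map factors through $\mathfrak a/\mathfrak a^2$. Let $\omega_G$ be the projective $R$-module of rank one with $\pi_0\omega_G=\mathfrak a/\mathfrak a^2$. We get a homotopy class of $A$-linear maps
$$\beta:\omega_G\otimes_R\Sigma^{2,1}A\to A.$$

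\begin{definition}
A preorientation is an {\it orientation} if $\beta$ is an equivalence.
\end{definition}

This is \cite[Definition 4.3.9]{E2} with $\PP^1$ in place of $S^2$. If $t$ is a coordinate, we write $x\in\tilde A^{0,0}(\PP^\infty)$ for its image, and identify $\beta$ with $x|_{\PP^1}\in\pi_{2,1}A$.

\begin{proposition}\label{classifier}
(i) Preorientations and orientations of $G$ are corepresented by motivic $R$-algebras $P_G$ and $\Or_G=P_G[\beta^{-1}]$.

(ii) These commute with base change in $R$ and in $S$. For $S=\Spec\C$, the Betti realization $\Real\Or_G$ is Lurie's orientation classifier of $G$.

(iii) For the formal multiplicative group $\hGm$ over $\Sph$ we have $P_{\hGm}=\Sigma^\infty_T(BGL_1)_+$.
\end{proposition}

\proof
(i) By (\ref{preformula}), the functor $\Pre(G;-)$ is accessible and preserves limits. This gives $P_G$. The cofiber of the universal $\beta$ is a dualizable $P_G$-module, so the localization of $P_G$-modules away from it is smashing. The localized unit $P_G[\beta^{-1}]$ is the initial $P_G$-algebra over which $\beta$ is an equivalence.

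(ii) Base change in $R$ is clear. Let $\Phi$ be pullback along $S'\to S$ or Betti realization, with right adjoint $\Phi_*$. Then $(\Phi_*A)(X)=\map(\Phi\Sigma^\infty_TX_+,A)$. Unstably, $\Phi$ takes the abelian group object $BGL_1$ to $BGL_1$, respectively to $K(\Z,2)$, compatibly with the maps from $\PP^1$. So by (\ref{preformula}), the (pre)orientations over $\Phi_*A$ are the (pre)orientations over $A$.

(iii) The presheaf $\hGm(A)$ is objectwise a union of components of $\Gm(A)$ containing the unit. Hence $\Pre(\hGm;A)=\Map_{\Ab(\cP)}(BGL_1,\Gm(A))$, and Proposition \ref{adj} applies.
\qed

\subsection{The formal group of algebraic cobordism}

Let $M=\bigoplus_{n\in\Z}\Sigma^{2n,n}MGL$ be periodic algebraic cobordism. It is a motivic ring under $MGL$ \cite[Theorem 16.19]{BH}, with a unit $u\in\pi_{2,1}M$. If $c$ is the usual orientation of $MGL$ and $y=uc$, then $M^{0,0}(\PP^\infty)=\pi_{0,0}M[[y]]$. In this subsection we put $B=\tau_{\geq0}M(S)$.

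\begin{proposition}\label{quillen}
There is a formal group $H_M$ over $B$, with $\pi_0\OO_{H_M}=M^{0,0}(\PP^\infty)$ and the usual group law, such that for every $G$
$$M\otimes P_G\simeq M\otimes_BQ(G,H_M),\qquad M\otimes\Or_G\simeq M\otimes_BI(G,H_M).$$
The universal homomorphism $H_M\to G$ is given on $\pi_0$ by the map $\pi_0\OO_G\to(M\otimes P_G)^{0,0}(\PP^\infty)$.
\end{proposition}

\proof
The symmetric monoidal functor $M\otimes_B-$ from $B$-modules to $M$-modules has right adjoint $K\mapsto K(S)$. This right adjoint preserves sums, because the unit of $SH(S)$ is compact. Since $\Omega^\infty B=\Omega^\infty M(S)$, it follows that $M\otimes_B-$ is a symmetric monoidal equivalence from the $\infty$-category of sums of copies of $B$ to that of sums of copies of $M$.

By the projective bundle formula and periodicity, each coalgebra $M\otimes\Sigma^\infty_T(BGL_1^\Lambda)_+$ is a sum of copies of $M$. So these coalgebras descend, naturally in $\Lambda$ and compatibly with tensor products, to $B$-coalgebras $C^\Lambda$ which are free as modules. The coalgebra $\pi_0C^\Z$ has a basis dual to the powers of $y$. Hence $C^\bullet=C_{H_M^\bullet}$ for a formal group $H_M$.

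For a motivic ring $A$ under $M$, adjunction gives equivalences of rings
$$A(BGL_1^\Lambda)\simeq\map_M(M\otimes_BC^\Lambda,A)\simeq\map_B(C^\Lambda,A(S)),$$
natural in $A$ and $\Lambda$. If $A$ is also an $R$-algebra, then (\ref{homformula}) and (\ref{preformula}) yield
$$\Pre(G;A)\simeq\Hom(H_M,G)(A(S)).$$
On motivic rings under $M\otimes R$, the left side is corepresented by $M\otimes P_G$ and the right side by $M\otimes_BQ(G,H_M)$.

Working locally on $R$, choose a coordinate and write $x=a_1y+a_2y^2+\cdots$. Then $\beta=a_1u$. So the preorientation is an orientation if and only if $a_1$ is a unit, that is, if and only if the homomorphism is an isomorphism.
\qed

\begin{corollary}\label{overQ}
(i) Let $S=\Spec\Q$. Then $G$ is flat if and only if $(M\otimes\Or_G)(S)$ is flat over $M(S)$.

(ii) The formal group $\hGm$ is flat over any flat $\Sph$-algebra.
\end{corollary}

\proof
Over $\Q$ we have $MGL_{2*,*}=\LL$, and $MGL_{a,b}=0$ for $a<2b$. Both facts follow from the convergent slice spectral sequence of $MGL$ \cite[section 8]{Hoy}. Thus $B=M(S)$, $\pi_0B=\LL$, and $H_M$ reduces to $H_\LL$. Taking global sections in Proposition \ref{quillen} gives
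$$(M\otimes P_G)(S)=Q(G,H_M),\qquad(M\otimes\Or_G)(S)=I(G,H_M).$$
Now (i) follows from Lemma \ref{flatbasic}(i). For $\hGm$ over $\Sph$, Proposition \ref{classifier}(iii) shows that $Q(\hGm,H_M)$ is free over $B$. So its localization $I(\hGm,H_M)$ is flat, and (ii) follows using Lemma \ref{flatbasic}(ii).
\qed

\subsection{A criterion for flatness}

We use $p$-divisible groups over connective rings as in \cite[section 2]{E2}. They are certain functors $\cG$ from connective algebras to $\Ab(\Spc)$, for which each $\cG[p^n]$ is finite flat. We write $\BT(A)$ for the space of $p$-divisible groups over $A$. Over a $p$-complete ring, $\cG$ has an identity component $\cG^\circ$. For truncated $A$ in which $p$ is nilpotent, $\cG^\circ(A)$ is the fiber of $\cG(A)\to\cG((\pi_0A)_{red})$ \cite[Theorem 2.0.8]{E2}. Over an $\F_p$-algebra, the functor $\cG\mapsto\cG^\circ$ is fully faithful on connected $p$-divisible groups \cite[section 2.3]{E2}.

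\begin{theorem}\label{criterion}
Let $G$ be a formal group over a connective ring $R$ with $\pi_0R$ noetherian. Assume the following.

(a) $R\otimes\Q$ is discrete.

(b) For every prime $p$ there is a $p$-divisible group $\cG$ over $R^\wedge_p$ with identity component $G$, such that
$$\Map(R,A)\to\Map(R,\pi_0A)\times_{\BT(\pi_0A)}\BT(A)$$
is an equivalence for every truncated connective $\F_p$-algebra $A$.

Then $G$ is flat.
\end{theorem}

The proof requires two lemmas. In both we keep the hypotheses of the theorem, fix a formal group $H$ of finite height $m$ over $\F_p$, and put $I=I(G,H)$ and $J=\pi_0I$. For a map $z:I\to\kappa$ to an algebraically closed field, set
$$\Theta(I)=\kappa\otimes_{\kappa\otimes_{\F_p}I}\kappa,$$
and define $\Theta(J)$ in the same way. The $\kappa$-algebra $\Theta(I)$ corepresents the loop space functor $A\mapsto\Omega_z\Map_{\F_p}(I,A)$.

\begin{lemma}\label{loops}
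The ring $\pi_*\Theta(I)$ is the exterior algebra on $\pi_1\Theta(I)$.
\end{lemma}

\proof
The point $z$ consists of a map $R\to\kappa$ and an isomorphism $H_\kappa\cong G_\kappa$. As $\kappa$ is algebraically closed, $\cG_\kappa=\cG'\oplus\cE$, where $\cG'$ is connected with identity component $H_\kappa$ and $\cE=(\Q_p/\Z_p)^d$.

Let $A$ be a truncated connective $\kappa$-algebra. Write $\Hom^1$ for the fiber over $0$ of the map from homomorphisms over $A$ to homomorphisms over $\pi_0A$. By (b), the loop space of $\Map(R,A)$ is the space of automorphisms of $\cG_A$ which reduce to the identity over $\pi_0A$. Any endomorphism reducing to the identity is invertible. Subtracting the identity therefore gives
$$\Omega_z\Map_{\F_p}(I,A)\simeq\mathrm{fib}\big(\Hom^1(\cG,\cG)\to\Hom^1(H,H)\big).$$
Decompose the source into its four matrix entries. The two entries with target $\cE$ are contractible, because $\cE$ is \'etale. The entry $\Hom^1(\cG',\cG')$ maps by an equivalence to $\Hom^1(H,H)$. Hence the fiber is
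$$\Hom^1(\cE,\cG')=\Map_{H\Z}(\Q_p/\Z_p,K)^d,$$
where $K$ is the fiber of $H(A)\to H(\pi_0A)$ in connective $H\Z$-modules.

We claim that each $\pi_iK$ is killed by a power of $p$. The map $A\to\pi_0A$ is a finite composite of square-zero extensions $A'\to A''$, with $A'=A''\times_{A''\oplus\Sigma N}A''$. The fiber of $H(A')\to H(A'')$ is the loop space of the fiber of $H(A''\oplus\Sigma N)\to H(A'')$. The latter is a space of $\kappa$-linear derivations, so its homotopy groups are $\kappa$-vector spaces. This proves the claim.

It follows that $\Map_{H\Z}(\Z[1/p],K)$ is contractible. The sequence $\Z\to\Z[1/p]\to\Q_p/\Z_p$ then gives
$$\Map_{H\Z}(\Q_p/\Z_p,K)\simeq\Omega K\simeq\Omega H(A).$$
All these equivalences are natural in $A$, and a connective ring is determined by its maps to truncated rings. Therefore $\Theta(I)\simeq(\kappa\otimes_{\kappa[[t]]}\kappa)^{\otimes d}$, whose homotopy ring is exterior on $d$ generators of degree one.
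\qed

\begin{lemma}\label{discrete}
The ring $I$ is discrete.
\end{lemma}

\proof
Let $\Spec Y$ be the locally closed subscheme of $\Spec\pi_0R$ where $p,v_1,\dots,v_{m-1}$ vanish and $v_m$ is invertible. It is affine and noetherian. By Lazard's theorem on isomorphisms of formal groups of height $m$, the ring $J$ is a filtered colimit of finite \'etale covers of $Y$.

Fix $z$ as above, lying over the prime $\mathfrak p\subset Y$, and put $J_\kappa=\kappa\otimes_{\F_p}J$. The cofiber of $I\to J$ is $2$-connective. By the bar construction, the cofiber of $\Theta(I)\to\Theta(J)$ is $3$-connective. So this map is bijective on $\pi_1$ and surjective on $\pi_2$. By Lemma \ref{loops}, the group $\Tor_2^{J_\kappa}(\kappa,\kappa)$ is spanned by products of elements of $\Tor_1$.

We use two facts about Andr\'e--Quillen homology \cite[chapters VI and XV]{An}. The quotient of $\Tor_2$ by such products is $AQ_2(\kappa/J_\kappa;\kappa)$. A noetherian local ring is regular if $AQ_2$ of its residue field over it vanishes. Since $J$ is ind-\'etale over $Y$ and $k(\mathfrak p)$ is separable over $\F_p$, the transitivity sequences give
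$$0=AQ_2(\kappa/J_\kappa;\kappa)\cong AQ_1(J/\F_p;\kappa)\cong AQ_1(Y/\F_p;\kappa)\cong AQ_2(k(\mathfrak p)/Y;\kappa).$$
Every $\mathfrak p$ arises from some $z$, so $Y$ is regular.

By Popescu's theorem \cite{Po}, the ring $Y$, and hence $J$, is a filtered colimit of smooth $\F_p$-algebras. Thus $\pi_*\Theta(J)$ is also the exterior algebra on its $\pi_1$. It follows that $\Theta(I)\to\Theta(J)$ is an equivalence.

Write $L$ for the cotangent complex of $E_\infty$-rings. We have $L_{\Theta(I)/\kappa}\otimes_{\Theta(I)}\kappa\simeq\Sigma(L_{I/\F_p}\otimes_I\kappa)$, and likewise for $J$. So $L_{J/I}\otimes_J\kappa=0$ for every $z$. The local rings of $J\otimes_Yk(\mathfrak p)$ are fields, hence $L_{J/I}\otimes_Yk(\mathfrak p)=0$ for every $\mathfrak p$. As $Y$ is noetherian, this forces $L_{J/I}=0$. A map of connective rings which is bijective on $\pi_0$ and has vanishing cotangent complex is an equivalence \cite[7.4.3.4]{HA}.
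\qed

\proofof{Theorem \ref{criterion}}
Fix a prime $p=v_0$ and put
$$I_n=I(G,H_\LL)\otimes_\LL\LL_{(p)}/(v_0,\dots,v_{n-1}).$$
Then $I_{n+1}$ is the cofiber of $v_n:I_n\to I_n$.

First we show that each $I_n[v_n^{-1}]$ is discrete. Let $n\geq1$. After a faithfully flat extension of $\LL/(v_0,\dots,v_{n-1})[v_n^{-1}]$, the group $H_\LL$ becomes isomorphic to a formal group of height $n$ defined over $\F_p$. So Lemma \ref{discrete} applies. For $n=0$, hypothesis (a) shows that $G$ is a classical formal group over $R\otimes\Q$. It is therefore Zariski locally isomorphic to $\hGm$. Discrete $\Q$-algebras are flat over $\Sph$, so Corollary \ref{overQ}(ii) applies.

If $n$ exceeds the height of $\cG$, then $\pi_0I_n=0$, and so $I_n=0$. Suppose that $I_{n+1}$ is discrete. Then $v_n$ acts injectively on $\pi_0I_n$ and bijectively on $\pi_iI_n$ for $i\geq1$. Hence $\pi_iI_n=\pi_iI_n[v_n^{-1}]=0$ for $i\geq1$. By descending induction all $I_n$ are discrete.

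Thus $I(G,H_\LL)$ is discrete, and $p,v_1,v_2,\dots$ is a regular sequence on it for every $p$. It is faithfully flat over $\pi_0R$, and the ideals $(p,\dots,v_n)$ are invariant. So $\pi_0R$ is Landweber exact, which means that $I(G,H_\LL)$ is flat over $\LL$. Conclude by Lemma \ref{flatbasic}(i).
\qed

Hypothesis (a) can be read off from topology. Lurie calls $G$ {\it balanced} if its topological orientation classifier has no odd homotopy and the unit map from $R$ is bijective on $\pi_0$.

\begin{lemma}\label{balanced}
If $G$ is balanced, then $R\otimes\Q$ is discrete.
\end{lemma}

\proof
We may assume that $R$ is rational and that $G$ has a coordinate $t$. Then $R[t]$ is a free $R$-algebra, and $R\otimes_{R[t]}R\simeq R\otimes_{\OO_G}R$. So $\Omega^2G$ is corepresented by the free algebra $R[\beta]$ on a class of degree $2$, and the orientation classifier is $R[\beta^{\pm1}]$. The sum of its $\pi_0$ and $\pi_1$ is $\bigoplus_{n\geq0}\pi_nR$.
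\qed

\section{Proof of Theorems \ref{main2} and \ref{main3}}

\subsection{Landweber exactness}

We first construct $\phi$. Write $\Or=\Or_G$ and $R_0=\pi_0R$. The class $\beta^{-1}x\in\tilde\Or^{2,1}(\PP^\infty)$ is an orientation in the usual sense. Such classes correspond bijectively to maps of homotopy ring spectra $MGL\to\Or$ \cite[Proposition 2.2.6]{De}. By naturality in $\Lambda$ in (\ref{preformula}), the formal group law of $x$ is that of the coordinate $t$. So $MGL\to\Or$ and $R_0[\beta^{\pm1}]\to\Or_{**}$ agree on $\LL$, and together they define $\phi$. This transformation is multiplicative and compatible with base change in $R$.

Next we identify $\phi_{M\otimes X}$. Let $B=\tau_{\geq0}M(S)$ and $I=I(G,H_M)$. We have
$$MGL_{**}(M\otimes X)=M_{**}(X)[b_1,b_2,\dots],$$
where the $b_i$ are the coefficients of the strict isomorphism between the two formal group laws \cite[section 6]{NSO}. The degree zero part of $\pi_0B[u^{\pm1}][b_1,b_2,\dots]\otimes_\LL R_0[\beta^{\pm1}]$ classifies all isomorphisms between the laws of $y$ and of $t$, the leading coefficient being $\beta/u$. By Lemma \ref{isom} it is $\pi_0I$. Its map to $\pi_{0,0}(M\otimes\Or)$ classifies the power series expressing $x$ in terms of $y$. So by Proposition \ref{quillen}, $\phi_{M\otimes X}$ is the canonical map
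\begin{equation}\label{canonical}
M_{**}(X)\otimes_{\pi_0B}\pi_0I\to\pi_{**}\big((M\otimes X)\otimes_BI\big).
\end{equation}

\proofof{Theorem \ref{main2}}
Assume (i). We have seen that $R_0$ is then Landweber exact. The flat module $I$ is a filtered colimit of finite free $B$-modules \cite[7.2.2.15]{HA}, so (\ref{canonical}) is an isomorphism. As $MGL$ is a summand of $M$, the map $\phi_{MGL\otimes X}$ is an isomorphism too. The unit $X\to MGL\otimes X$ and the actions of $MGL$ on $MGL$ and on $\Or$ exhibit $\phi_X$ as a retract of $\phi_{MGL\otimes X}$. This proves (ii).

Clearly (ii) implies (iii). Assume (iii). Then $\pi_0I$ is flat over $\pi_0B$, by Landweber exactness. Taking the unit for $X$ in (\ref{canonical}) shows that $(M\otimes\Or)(S)$ is flat over $M(S)$. So $G$ is flat by Corollary \ref{overQ}(i).
\qed

\subsection{Smooth elliptic curves}

We need the following results of Lurie.

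\begin{itemize}
\item[(L1)] Strict elliptic curves over connective rings are classified by a spectral Deligne--Mumford stack $\M^s$ with underlying classical stack $\M$ \cite[Theorem 2.4.1]{E1}.
\item[(L2)] (Serre--Tate) Let $A'\to A$ be a square-zero extension of connective rings by a shift of a discrete module killed by a power of $p$. Then lifting a strict elliptic curve $E$ from $A$ to $A'$ is equivalent to lifting $E[p^\infty]$ \cite[Theorem 7.0.1]{E1}.
\item[(L3)] A strict elliptic curve has a formal group $\widehat E$, which over a $p$-complete ring is $E[p^\infty]^\circ$ \cite[sections 7.1 and 7.4]{E2}.
\item[(L4)] If $\Spec R\to\M^s$ is \'etale, then $\widehat E$ is balanced over $R$ \cite[section 7.3]{E2}.
\end{itemize}

\begin{proposition}\label{ellflat}
If $\Spec R\to\M^s$ is \'etale, then the formal group $\widehat E$ over $R$ is flat.
\end{proposition}

\proof
We apply Theorem \ref{criterion}. The ring $\pi_0R$ is of finite type over $\Z$. Hypothesis (a) follows from (L4) and Lemma \ref{balanced}. For (b), take $\cG=E[p^\infty]$ and use (L3). For a truncated connective $\F_p$-algebra $A$, \'etaleness gives
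$$\Map(R,A)\simeq\Map(R,\pi_0A)\times_{\M^s(\pi_0A)}\M^s(A).$$
Applying (L2) along the Postnikov tower of $A$ gives $\M^s(A)\simeq\M^s(\pi_0A)\times_{\BT(\pi_0A)}\BT(A)$.
\qed

Let $\mathcal Y$ be any connective spectral Deligne--Mumford stack with a formal group $G$. Its \'etale site is that of its underlying classical stack. Define a presheaf of motivic rings on the affine objects of this site by
$$\Or_{\mathcal Y}(\Spec R)=\Or_{G_R}.$$
For $R\to R'$ and compact $X\in SH(S)$, Proposition \ref{classifier}(ii) gives $\map(X,\Or_{G_{R'}})=R'\otimes_R\map(X,\Or_{G_R})$. So $\Or_{\mathcal Y}$ is a sheaf, by \'etale descent for modules.

The sheaf $\Or_{\M^s}$ will be the restriction of $\Om$ to $\M$. It satisfies Theorem \ref{main3}(ii). Indeed, let $\Spec R\to\M^s$ be the \'etale map lifting $U\to\M$. A map $\Or_{\M^s}(U)\to A$ consists of a map $R\to\tau_{\geq0}A(S)$ and an orientation. By \'etaleness, the former is a strict elliptic curve over $\tau_{\geq0}A(S)$ with a lift of its underlying classical curve to $U$.

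\subsection{The cusp}

Let $\Sph[[q]]$ be the $q$-adic completion of the monoid ring $\Sph[\mathbf N]$, and let $W=\Sph[[q]][q^{-1}]$. Both are flat over $\Sph$, and $\pi_0W=\Z((q))$.

We will twice use the following classical fact. Weierstrass coordinates $(X,Y)$ on a smooth or nodal cubic correspond bijectively, via $t=-X/Y$, to coordinates on its formal group modulo $t^5$.

\begin{proposition}\label{tate}
The Tate curve over $\Z((q))$, together with the canonical isomorphism between $\hGm$ and its formal group, lifts to $W$.
\end{proposition}

\proof
Let $\mathcal X$ be the stack of strict elliptic curves $E$ with an isomorphism $\hGm\simeq\widehat E$. It is affine over $\M^s$ by Lemma \ref{isom}. By the fact just recalled, its underlying classical stack maps over $\M$ to the scheme of smooth Weierstrass equations. That scheme is affine, and affine over $\M$. So the underlying stack of $\mathcal X$ is an affine scheme, and $\mathcal X=\Spec V$ for a connective ring $V$.

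Each higher homotopy group of $W$ is killed by a positive integer. Hence
$$W\simeq\pi_0W\times_{\prod_p\pi_0(W^\wedge_p)}\prod_pW^\wedge_p.$$
It therefore suffices to lift the classical map $V\to\pi_0(W^\wedge_p)$ to $W^\wedge_p$ for each $p$.

On connective $\Sph[q^{\pm1}]$-algebras, let $\Gm/q^\Z$ be the cofiber of $q:\Z\to\Gm$ in Zariski sheaves of connective $H\Z$-modules. For a finite abelian $p$-group $F$, the sheaf $\Hom(F,\Gm/q^\Z)$ maps to the constant sheaf $\mathrm{Ext}(F,\Z)$. Over the class $\chi$ of an extension $0\to\Z\to F_\chi\to F\to0$, the fiber is the space of extensions of $q$ to a homomorphism $F_\chi\to\Gm$. By Proposition \ref{adj} for the trivial site, this fiber is corepresented by $\Sph[F_\chi]$. So $\Hom(F,\Gm/q^\Z)$ is corepresented by $\prod_\chi\Sph[F_\chi]$, which is finite free over $\Sph[q^{\pm1}]$.

Put $\cK=\mathrm{colim}_n\Hom(\Z/p^n,\Gm/q^\Z)$. On $\pi_0$ its terms are the group schemes $T[p^n]$ of \cite[8.7]{KM}. In particular the maps $p:\cK[p^{n+1}]\to\cK[p^n]$ are faithfully flat, and $\cK$ is a $p$-divisible group. It is an extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$, so its identity component over $W_p^\wedge$ is $\hGm$. Over $\Z((q))$ it is the $p$-divisible group of the Tate curve, compatibly with the canonical inclusion of $\mu_{p^\infty}$ \cite[8.8]{KM}.

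Apply (L2) along the Postnikov tower of $W^\wedge_p$. We obtain compatible lifts $E$ of the Tate curve to all $\tau_{\leq n}W^\wedge_p$, with $E[p^\infty]\simeq\cK$. By (L3) they come with compatible isomorphisms $\hGm\simeq\widehat E$ lifting the canonical one. Passing to the limit gives the map $V\to W^\wedge_p$.
\qed

\remark
The analogous curve over $KU((q))$ is constructed in \cite{DL}, also from the Katz--Mazur groups and the Serre--Tate theorem. A different, toric construction over the sphere is sketched in \cite[section 4.3]{Lu}.

\proofof{Theorem \ref{main3}(i)--(iii)}
The group $C_2=\Z^\times$ acts naturally on every $H\Z$-module. It therefore acts on all strict elliptic curves and formal groups, compatibly with all homomorphisms and with formal completion. So $\hGm$ defines a formal group on $\cT=\Spec\Sph[[q]]\times BC_2$. Setting $\cT^\circ=\Spec W\times BC_2$, Proposition \ref{tate} gives a diagram
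$$\M^s\longleftarrow\cT^\circ\longrightarrow\cT$$
of stacks with formal groups. The underlying classical stacks map compatibly to $\Mbar$, by means of the Tate curve over $\Z[[q]]$.

Let $U=\Spec R_0$ be \'etale over $\Mbar$, and let $U_1$, $U_{12}$, $U_2$ be its pullbacks to these three classical stacks. They are affine. For $U_1$ this is clear, and the other two are quotients of affine schemes by free actions of $C_2$. Call their coordinate rings $R_1$, $R_{12}$, $R_2$. Define
\begin{equation}\label{glue}
\Om(U)=\Or_{\M^s}(U_1)\times_{\Or_{\cT^\circ}(U_{12})}\Or_{\cT}(U_2).
\end{equation}
This is a sheaf, being a limit of sheaves, and it extends uniquely to non-affine $U$. If $U$ lies over $\M$, then $U_2=U_{12}$ and $\Om(U)=\Or_{\M^s}(U)$. So (ii) holds. Part (iii) follows from Proposition \ref{classifier}(ii), because base change is exact.

For (i), note that the formal groups on all three spectral stacks are flat on affine \'etale charts. For $\M^s$ this is Proposition \ref{ellflat}. For $\cT$ and $\cT^\circ$, pass to the double cover and use Corollary \ref{overQ}(ii) and Lemma \ref{flatbasic}(ii). So Theorem \ref{main2} computes the three terms of (\ref{glue}), using the coordinates induced from $U$.

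The vanishing locus of $\Delta$ in $\Mbar$ is $\Spec\Z\times BC_2$, and the discriminant of the Tate curve is a unit multiple of $q$ \cite[VII]{DR}. Thus $\Delta$ is a non-zero-divisor in $R_0$ and $R_2$, and $R_0/\Delta\cong R_2/\Delta$. It follows that $R_1/R_0\cong R_{12}/R_2$. In other words, the sequence
\begin{equation}\label{mv}
0\to R_0\to R_1\oplus R_2\to R_{12}\to0
\end{equation}
is exact. Since $R_{12}$ is Landweber exact and $MGL_{**}(X)$ is an $MU_*MU$-comodule, we have $\Tor_1^\LL(MGL_{**}(X),R_{12}[\beta^{\pm1}])=0$. So (\ref{mv}) stays exact after adjoining $\beta^{\pm1}$ and tensoring with $MGL_{**}(X)$. Comparing with the Mayer--Vietoris sequence of (\ref{glue}) gives the isomorphism in (i). It is multiplicative because both sides embed multiplicatively in the product of the theories for $U_1$ and $U_2$.
\qed

\subsection{Betti realization}

Now let $S=\Spec\C$. By Proposition \ref{classifier}(ii), the sheaf $U\mapsto\Real\Om(U)$ on affines is given by (\ref{glue}) with Lurie's orientation classifiers. Over $\M$ this is Lurie's construction of $\OO^{top}$. The terms for $\cT$ and $\cT^\circ$ are \'etale locally flat extensions of $KU$. So by (\ref{mv}), on all of $\Mbar$ we obtain a sheaf of $E_\infty$-rings whose values on affines are, naturally in $U$, the elliptic cohomology theories of the given curves. By \cite{Da}, any such sheaf is equivalent to the Goerss--Hopkins--Miller sheaf $\OO^{top}$.

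It remains to commute $\Real$ with the infinite limit defining global sections. By part (i), $\pi_{**}(\Om\otimes X)$ is a quasi-coherent sheaf on $\Mbar$ for every $X$.

\begin{lemma}\label{vanishing}
There is a dualizable $D\in SH(\C)$ with $\Real D\otimes\Q\neq0$ such that, for all $X$, the sheaf $\pi_{**}(\Om\otimes D\otimes X)$ has no cohomology in degrees $\geq2$ on $\Mbar$ or on $\M$.
\end{lemma}

\proof
Let $\mathcal W$ be a vector bundle on $\Mbar_{(p)}$ whose fiber at each geometric point is a projective representation of the automorphism group $\Pi$ of that point. We claim that $\mathcal W\otimes\mathcal F$ has no cohomology in degrees $\geq2$, for any quasi-coherent $\mathcal F$. The coarse moduli space is the projective line (the affine line in the case of $\M$), so it suffices that the higher direct images vanish. Their stalks are the groups $H^s(\Pi,\mathcal W_A\otimes_A\mathcal F_A)$, where $A$ is a strictly henselian local ring of the stack. By Higman's criterion, the identity of the closed fiber of $\mathcal W_A$ is a trace $\sum_{g\in\Pi}gfg^{-1}$. Lift $f$ to $\mathcal W_A$. The trace of the lift is an equivariant automorphism. Being a trace, it induces zero on $H^s(\Pi,\mathcal W_A\otimes_A\mathcal F_A)$ for $s>0$. This proves the claim. For $p\geq5$ it applies to the trivial bundle.

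For $p=2,3$ we use J.~Smith's idempotents \cite[Appendix C]{Ra}. Let $\mathcal V$ be the rank $5$ bundle dual to $\OO_{\widehat E}/\mathfrak a^5$. Each $\Pi$ acts faithfully on its fiber, by the fact about Weierstrass coordinates. Let $n=10(p-1)$ and $Z=(\Sigma^\infty_T\PP^4_+)^{\otimes n}$. The projective bundle formula gives, equivariantly for $\Sigma_n$,
$$\pi_{**}(\Om\otimes Z\otimes X)=\mathcal V^{\otimes n}\otimes\pi_{**}(\Om\otimes X).$$

The hook lengths of the partition $(p-1)\cdot(4,3,2,1)$ are prime to $p$, so its Young idempotent $e$ lies in $\Z_{(p)}[\Sigma_n]$. For a $5$-dimensional vector space $V$ in characteristic $p$, the space $eV^{\otimes n}$ is the Steinberg representation of $GL(V)$. It is nonzero and projective over $GL_5(\F_p)$. By the Jordan normal form, it is then projective over every subgroup of order $p$ of $GL(V)$. The Sylow $p$-subgroups of $\Pi$ are cyclic or quaternion, and projectivity is detected on elementary abelian subgroups \cite{Ch}. So the claim applies to $\mathcal W=e\mathcal V^{\otimes n}$.

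Choose an integer $k$ prime to $p$ with $ke$ integral, and let $D_p$ be the cofiber of $k(1-e):Z\to Z$. After localization at $p$ it is $eZ\oplus\Sigma eZ$. Put $D=D_2\otimes D_3$. Then $\Real D\otimes\Q\neq0$. The vanishing can be checked after localization at each prime, where it follows from the claim.
\qed

\proofof{Theorem \ref{main3}(iv)}
Write $\Gamma$ for sections over $\Mbar$ or over $\M$, computed as the limit over the \v Cech nerve of an affine \'etale cover. Recall that $SH(\C)$ is generated by compact objects which are dualizable.

By Lemma \ref{vanishing}, the descent spectral sequence for $\Gamma(\Om\otimes D\otimes X)$ is concentrated in two lines. So the homotopy groups of this object commute with sums in $X$. The same holds for maps into it from any dualizable object, whose dual can be absorbed into $X$. Hence $X\mapsto\Gamma(\Om\otimes D\otimes X)$ preserves colimits. The map
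$$\Gamma(\Om)\otimes D\otimes X\to\Gamma(\Om\otimes D\otimes X)$$
is an equivalence for dualizable $X$, and therefore for all $X$.

Take $X=\Real_*\Sph$, where $\Real_*$ is right adjoint to $\Real$. For every $Y$ we have $(Y\otimes\Real_*\Sph)(S)\simeq\Real Y$, since both sides preserve colimits and agree for dualizable $Y$. So the ring map
$$\Real\Gamma(\Om)\to\Gamma(\Real\Om)\simeq\Gamma(\OO^{top})$$
becomes an equivalence after smashing with $\Real D$. This is a finite spectrum with nonzero rational homology. By the thick subcategory theorem \cite{Ra}, smashing with it detects equivalences.
\qed

\section{Algebraic $K$-theory and motivic Lubin--Tate theories}

We close with two further applications. The first returns to the multiplicative group. In \cite[section 5]{Ho}, the following statement was predicted for any reasonable notion of motivic orientation, on the basis of the main theorem of that article.

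\begin{corollary}
For every motivic ring $A$, the space of orientations of $\hGm$ over $A$ is equivalent to the space of $E_\infty$-maps $KGL\to A$.
\end{corollary}

\proof
By Proposition \ref{classifier}, $\Or_{\hGm}=\Sigma^\infty_T\PP^\infty_+[\beta^{-1}]$, where $\beta$ is the reduced class of $\PP^1\subset\PP^\infty$. This is $KGL$ by the motivic Snaith theorem \cite{GS}, \cite{SO}. The $E_\infty$-structure on $KGL$ is unique \cite{NSO2}.
\qed

In this case Theorem \ref{main2} recovers the motivic Conner--Floyd isomorphism.

The second application covers all heights. Let $\cG_0$ be a connected one-dimensional $p$-divisible group of height $n$ over a perfect field $k$. Let $R$ be its spectral deformation ring \cite[section 3]{E2}. This is a connective noetherian ring with $\pi_0R=W(k)[[u_1,\dots,u_{n-1}]]$, and it carries the universal deformation $\cG$.

\begin{corollary}
The formal group $\cG^\circ$ is flat. Hence its orientations are classified by a motivic $E_\infty$-ring which represents the motivic Lubin--Tate theory of $(k,\cG_0)$, functorially in this pair.
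\end{corollary}

\proof
We apply Theorem \ref{criterion}. The group $\cG^\circ$ is balanced \cite[Theorem 6.0.3]{E2}, which gives (a). Hypothesis (b) is empty at primes other than $p$.

The functor $\BT$ is infinitesimally cohesive and has a cotangent complex, which is almost perfect at points of characteristic $p$ \cite[section 3.2]{E2}. The cotangent complex of the $F$-finite noetherian ring $\pi_0R/p$ is almost perfect \cite[section 3.3]{E2}. As $R$ is noetherian, the same follows for $L_R\otimes_R\pi_0R/p$. So the relative cotangent complex of $\Spec R\to\BT$ restricts to an almost perfect module over the local ring $\pi_0R/p$. It vanishes at the closed point, by the universal property of $R$. By Nakayama's lemma it vanishes over $\pi_0R/p$. Now (b) follows by induction on the Postnikov tower of $A$.
\qed

For finite $k$, the existence of the $E_\infty$-structure and of the action of the Morava stabilizer group is due to Mazel-Gee \cite{MG}. The corollary adds the universal property and allows every perfect field.

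\begin{thebibliography}{GIKR}

\bibitem[An]{An} M. Andr\'e, {\it Homologie des alg\`ebres commutatives}, Springer, 1974.

\bibitem[BH]{BH} T. Bachmann, M. Hoyois, {\it Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).

\bibitem[Ch]{Ch} L. Chouinard, Projectivity and relative projectivity over group rings, J. Pure Appl. Algebra 7 (1976).

\bibitem[Da]{Da} J. M. Davies, Elliptic cohomology is unique up to homotopy, J. Aust. Math. Soc. 115 (2023).

\bibitem[DL]{DL} J. M. Davies, S. Linskens, On the derived Tate curve and global smooth Tate $K$-theory, arXiv:2503.04494.

\bibitem[De]{De} F. D\'eglise, Orientation theory in arithmetic geometry, arXiv:1111.4203.

\bibitem[DR]{DR} P. Deligne, M. Rapoport, Les sch\'emas de modules de courbes elliptiques, in Lecture Notes in Math. 349, Springer, 1973.

\bibitem[Em]{Em} K. Emming, Filtrations in $\C$-motivic stable homotopy theory, arXiv:2608.04877.

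\bibitem[GS]{GS} D. Gepner, V. Snaith, On the motivic spectra representing algebraic cobordism and algebraic $K$-theory, Doc. Math. 14 (2009).

\bibitem[GIKR]{GIKR} B. Gheorghe, D. Isaksen, A. Krause, N. Ricka, $\C$-motivic modular forms, J. Eur. Math. Soc. 24 (2022).

\bibitem[Gr]{Gr} R. Gregoric, Moduli stack of oriented formal groups and cellular motivic spectra over $\C$, arXiv:2111.15212.

\bibitem[Ho]{Ho} J. Hornbostel, Preorientations of the derived motivic multiplicative group, Algebr. Geom. Topol. 13 (2013); with an erratum from 2017, arXiv:1005.4546.

\bibitem[Hoy]{Hoy} M. Hoyois, From algebraic cobordism to motivic cohomology, J. Reine Angew. Math. 702 (2015).

\bibitem[KM]{KM} N. Katz, B. Mazur, {\it Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, 1985.

\bibitem[Lu]{Lu} J. Lurie, A survey of elliptic cohomology, in {\it Algebraic Topology}, Abel Symp. 4, Springer, 2009.

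\bibitem[HTT]{HTT} J. Lurie, {\it Higher topos theory}, Ann. of Math. Studies 170, 2009.

\bibitem[HA]{HA} J. Lurie, {\it Higher algebra}, 2017.

\bibitem[E1]{E1} J. Lurie, Elliptic cohomology I: Spectral abelian varieties, 2018.

\bibitem[E2]{E2} J. Lurie, Elliptic cohomology II: Orientations, 2018.

\bibitem[MM]{MM} A. Mathew, L. Meier, Affineness and chromatic homotopy theory, J. Topol. 8 (2015).

\bibitem[MG]{MG} A. Mazel-Gee, $\mathbb E_\infty$ automorphisms of motivic Morava $E$-theories, arXiv:1901.05713.

\bibitem[MV]{MV} F. Morel, V. Voevodsky, $\mathbf A^1$-homotopy theory of schemes, Publ. Math. IHES 90 (1999).

\bibitem[Mo]{Mo} J. Morris, Periodic phenomena in stable motivic homotopy theory, arXiv:2607.18165.

\bibitem[NSO]{NSO} N. Naumann, M. Spitzweck, P. A. {\O}stv{\ae}r, Motivic Landweber exactness, Doc. Math. 14 (2009).

\bibitem[NSO2]{NSO2} N. Naumann, M. Spitzweck, P. A. {\O}stv{\ae}r, Existence and uniqueness of $E_\infty$ structures on motivic $K$-theory spectra, J. Homotopy Relat. Struct. 10 (2015).

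\bibitem[PS]{PS} D. Pavlov, J. Scholbach, Symmetric operads in abstract symmetric spectra, J. Inst. Math. Jussieu 18 (2019); arXiv:1410.5699.

\bibitem[Po]{Po} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. 104 (1986).

\bibitem[Ra]{Ra} D. Ravenel, {\it Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, 1992.

\bibitem[Ri]{Ri} N. Ricka, Motivic modular forms from equivariant stable homotopy theory, arXiv:1704.04547.

\bibitem[SO]{SO} M. Spitzweck, P. A. {\O}stv{\ae}r, The Bott inverted infinite projective space is homotopy algebraic $K$-theory, Bull. Lond. Math. Soc. 41 (2009).

\end{thebibliography}

\end{document}
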